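\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\eul}{\mathrm{e}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}

\title{Graph Sparsification by Edge Connectivity:\\ The Optimal Sampling Rate, and Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A {\em cut sparsifier} of a weighted graph with $n$ vertices and $m$ edges is a reweighted
subgraph that preserves the weight of every cut up to a factor of $(1\pm\epsilon)$.
Hariharan and Panigrahi~\cite{HP10}, and independently Fung and Harvey~\cite{FH10}, showed that
sampling edges in inverse proportion to their (standard) connectivities gives a sparsifier with
$O(n\log^2 n/\epsilon^2)$ edges. Hariharan and Panigrahi conjectured that one logarithmic factor
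can be removed. We prove the following, for graphs with arbitrary positive weights.
\begin{itemize}
\item The conjecture is true. Suppose an edge of weight $w_e$ and connectivity $k_e$ is sampled
with probability $\min(1,\rho w_e/k_e)$. Then all cuts are preserved except with probability
$120n^2\eul^{-\rho I(\epsilon)}$, where $I(\epsilon)=(1+\epsilon)\ln(1+\epsilon)-\epsilon$.
This gives sparsifiers with $O(n\log n/\epsilon^2)$ edges.
\item The resulting rate is optimal, including its leading constant. For every fixed $\epsilon$,
the worst-case threshold is $\rho=(2+o(1))\ln n/I(\epsilon)$.
\item A sparsifier with $O(n\log n/\epsilon^2)$ edges can be found in $O(m)$ time. This was known
for unweighted graphs. For arbitrary weights, the previous best bound was
$O(m\min(\alpha(n)\log(m/n),\log n))$, due to Forster and de Vos~\cite{FdV23}.
\item These results are instances of a sampling framework that needs no connectivity certificate
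and allows negatively dependent choices.
\end{itemize}
The main new tool is an entropy inequality that replaces cut counting and controls all
connectivity scales at once.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $G=(V,E)$ be an undirected graph with $n\ge 2$ vertices and $m$ edges, in which edge $e$ has
a real weight $w_e>0$. Parallel edges are allowed. For $S\subseteq V$, the {\em cut} $\delta(S)$
consists of the edges with exactly one endpoint in $S$. We write $d(S)$ for its total weight, and
$d(v)$ for $d(\{v\})$. A {\em skeleton} of $G$ is a reweighted subgraph on the vertex set $V$.
As in~\cite{HP10}, for $\epsilon\in(0,1]$ we write $G'\in(1\pm\epsilon)G$ if each cut $\delta(S)$ has
weight between $(1-\epsilon)d(S)$ and $(1+\epsilon)d(S)$ in the skeleton $G'$.

Building on Karger's work on uniform sampling~\cite{Karger99}, Bencz\'ur and Karger~\cite{BK}
showed that every graph has a skeleton in $(1\pm\epsilon)G$ with $O(n\log n/\epsilon^2)$ edges.
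They sample edges in inverse proportion to their {\em strong connectivities}. Spielman and
Srivastava~\cite{SS11} obtained the same size using {\em effective conductances}, and their
skeleton preserves all Laplacian quadratic forms. Batson, Spielman and Srivastava~\cite{BSS12}
reduced the size to $O(n/\epsilon^2)$ by a method that does not sample edges independently.
Strong connectivity and effective conductance are both lower bounds on the following more basic
parameter.

\begin{definition}
The {\em connectivity} $\kappa(u,v)$ of distinct vertices $u,v$ is the minimum of $d(S)$ over all
sets $S$ that separate them. For an edge $e=uv$, we put $k_e=\kappa(u,v)$.
{\em Connectivity sampling at rate $\rho$} keeps each edge $e$ independently with probability
$p_e=\min(1,\rho w_e/k_e)$, and gives it weight $w_e/p_e$ if it is kept.
\end{definition}

\noindent
Bencz\'ur and Karger asked whether connectivity sampling preserves cuts. The question was
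answered in two concurrent papers, which were later merged~\cite{FHHP19}.\footnote{These papers
first replace an edge of integer weight $w_e$ by $w_e$ parallel unit edges. This changes no
connectivity, so our results cover their scheme. We write {\em whp} for ``with probability
$1-n^{-\Omega(1)}$'', $\ln$ for the natural logarithm, $\eul$ for its base, and $\lg$ for the
binary logarithm.}

\begin{theorem}[Hariharan--Panigrahi~\cite{HP10}, Fung--Harvey~\cite{FH10}]
\label{thm:old}
In an unweighted multigraph, connectivity sampling at a suitable rate
$\rho=O(\log^2 n/\epsilon^2)$ gives a skeleton that has $O(n\log^2 n/\epsilon^2)$ edges in
expectation and lies in $(1\pm\epsilon)G$ whp.
\end{theorem}

\noindent
Hariharan and Panigrahi conjectured that the rate $O(\log n/\epsilon^2)$ suffices. To our
knowledge, Theorem~\ref{thm:old} has remained the best bound.

A second line of work concerns the time needed to find a skeleton with $O(n\log n/\epsilon^2)$
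edges. For unweighted graphs, $O(m)$ time suffices~\cite{HP10b,FHHP19}. For polynomially bounded
weights, the bound $O(m+n\log^4 n/\epsilon^2)$ of~\cite{HP10} was improved by Forster and de
Vos~\cite{FdV23} to $O(m+n\epsilon^{-2}\alpha(n)\log^2 n\,\log(\epsilon^{-1}\log n))$, where
$\alpha(n)$ is the inverse Ackermann function. For arbitrary weights, they obtained
$O(m\min(\alpha(n)\log(m/n),\log n))$. These are the best bounds that we know of.

\subsection{Our Results}

\paragraph{Sampling by Standard Connectivity.}
For $x>-1$, let
\[
I(x)=(1+x)\ln(1+x)-x
\]
be the exponent in the Chernoff bound. We have $I(\epsilon)\ge\epsilon^2/3$ on $(0,1]$, and
$I(\epsilon)\sim\epsilon^2/2$ as $\epsilon\to0$. Our first theorem proves the conjecture.

\begin{theorem}
\label{thm:standard}
Let $\epsilon\in(0,1]$ and $\rho>0$. Connectivity sampling at rate $\rho$ keeps at most
$\rho(n-1)$ edges in expectation, and the skeleton $G'$ satisfies
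\[
\pr[G'\notin(1\pm\epsilon)G]\le 120\,n^2\,\eul^{-\rho I(\epsilon)}.
\]
In particular, for any $\gamma>0$, the rate $\rho=3(\gamma+2)\ln n/\epsilon^2$ fails with
probability at most $120n^{-\gamma}$.
\end{theorem}

\noindent
Here $\eul^{-\rho I(\epsilon)}$ is the Chernoff bound for a single minimum cut. Preserving all
cuts therefore costs only a factor of $O(n^2)$, whatever the weights and however many different
connectivities occur. This cannot be improved by much.

\begin{theorem}
\label{thm:lower}
For all $n\ge3$, $\epsilon\in(0,1]$ and $\rho\ge2$, there is an unweighted multigraph on $n$
vertices for which connectivity sampling at rate $\rho$ fails with probability
$\Omega(\min(1,\,n^2\eul^{-\rho I(\epsilon)}/\rho))$. If $\epsilon$ and $\eta\in(0,2)$ are fixed and
$\rho=(2-\eta)\ln n/I(\epsilon)$, then the failure probability tends to $1$ as $n\to\infty$.
\end{theorem}

\noindent
So the worst-case threshold is $(2+o(1))\ln n/I(\epsilon)$, which is about $4\ln n/\epsilon^2$ for
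small $\epsilon$.

\paragraph{The Generic Framework.}
Theorem~\ref{thm:standard} is a special case of Theorem~\ref{thm:main}, which applies to any
unbiased, negatively dependent scheme in which no sampled edge is heavy compared to its
connectivity. It contains the framework theorem of~\cite{HP10}, and it does not require the
certificates used there.

\paragraph{A Linear-Time Algorithm.}
We assume, as does~\cite{FdV23}, that arithmetic operations, comparisons and the operation
$\lfloor\lg(\cdot)\rfloor$ on weights take constant time.

\begin{theorem}
\label{thm:algo}
Fix $\gamma>0$. There is a randomized algorithm that, given a graph $G$ with arbitrary positive
weights and $\epsilon\in(0,1]$, outputs a skeleton $G_\epsilon$ such that
$G_\epsilon\in(1\pm\epsilon)G$ with probability at least $1-n^{-\gamma}$. On every run, it takes
$O(m)$ time and $G_\epsilon$ has $O(n\log n/\epsilon^2)$ edges.
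\end{theorem}

\noindent
Our guarantees are for cuts only. We also do not reach $O(n/\epsilon^2)$ edges in linear time;
that size is known to be achievable in $m\cdot\mathrm{poly}(\log n,1/\epsilon)$ time~\cite{LS17}.

\paragraph{From Cut Counting to Entropy.}
The following notions are from~\cite{HP10}.

\begin{definition}
An edge $e$ is {\em $k$-heavy} if $k_e\ge k$. The {\em $k$-projection} of a cut is the set of its
$k$-heavy edges.
\end{definition}

\noindent
Theorem~\ref{thm:old} rests on an extension of Karger's cut counting theorem~\cite{Karger93}:
for $c\ge k$, the cuts of weight at most $c$ have at most $n^{2c/k}$ distinct
$k$-projections~\cite{HP10,FH10}. This bound is applied separately to each scale $k=2^i$, and the
extra logarithm comes from adding up the scales. The count can be nearly tight at $\Omega(\log n)$
scales in the same graph (see Section~\ref{sec:entropy}). We show, however, that no single
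{\em random} cut can have high entropy at many scales. Let $H$ denote Shannon entropy, with
natural logarithms, and let $h(q)=-q\ln q-(1-q)\ln(1-q)$.

\begin{theorem}
\label{thm:entropy}
Let $S$ be a random subset of $V$ with any distribution. Let $C_k$ be the $k$-projection of
$\delta(S)$, and let $q_e=\pr[e\in\delta(S)]$. Then
\[
\int_0^\infty H(C_k)\,dk\;\le\;2\sum_{e\in E}w_e\,h(q_e).
\]
If $d(S)\le c$ always, then the right side is at most $2c\ln(\eul n)$.
\end{theorem}

\noindent
Cut counting bounds each term $kH(C_k)$ by $2c\ln n$. Theorem~\ref{thm:entropy} gives essentially the
same bound for the integral over all scales. It is similar in spirit to Shearer's
lemma~\cite{CGFS86}. Like the counting proofs in~\cite{HP10,FH10}, its proof uses splitting-off.

\paragraph{Roadmap.}
Section~\ref{sec:framework} states the framework theorem and derives Theorem~\ref{thm:standard}.
Section~\ref{sec:proofs} proves Theorem~\ref{thm:entropy} and then the framework theorem.
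Section~\ref{sec:weighted} gives the linear-time algorithm. Section~\ref{sec:schemes} proves
Theorem~\ref{thm:lower} and treats other sampling schemes. Two elementary estimates are proved in
the appendix.

\section{The Generic Framework}
\label{sec:framework}

We describe a random skeleton $G'$ by random variables $X_e\ge0$, where $X_e$ is the weight of $e$
in $G'$ and $X_e=0$ means that $e$ is absent. For $\rho>0$, we call $G'$ a {\em $\rho$-sample} of
$G$ if it has the following three properties.
\begin{description}
\item[Unbiasedness] $\ex[X_e]=w_e$ for every edge $e$.
\item[$\rho$-smallness] For every edge $e$, either $X_e\le k_e/\rho$ always, or $X_e=w_e$ always.
\item[Negative dependence] If the real numbers $s_e$, $e\in E$, are all nonnegative or all
nonpositive, then $\ex[\exp(\sum_e s_eX_e)]\le\prod_e\ex[\exp(s_eX_e)]$.
\end{description}
The third property holds for independent variables, and more generally for negatively associated
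ones.

\begin{theorem}
\label{thm:main}
Let $G'$ be a $\rho$-sample of $G$, and let $d'(S)$ be the weight of $\delta(S)$ in $G'$. Then,
with $S$ ranging over the sets with $d(S)>0$,
\begin{align*}
\pr[\exists S:\ d'(S)\ge(1+x)d(S)]&\le60\,n^2\eul^{-\rho I(x)}&&\text{for }x>0,\\
\pr[\exists S:\ d'(S)\le(1+x)d(S)]&\le60\,n^2\eul^{-\rho I(x)}&&\text{for }-1<x<0.
\end{align*}
Consequently, $\pr[G'\notin(1\pm\epsilon)G]\le120\,n^2\eul^{-\rho I(\epsilon)}$ for every
$\epsilon\in(0,1]$.
\end{theorem}

\noindent
The idea of the proof is as follows. Condition on the event that some cut is badly sampled, and
let $S$ be such a cut. Then $S$ is a random set. At each scale $k$, the sampling error that $S$ can
collect on $k$-heavy edges is limited by the entropy of its $k$-projection and by the cost of the
conditioning. We integrate over $k$ and apply Theorem~\ref{thm:entropy}. This shows that the
conditioning must have been expensive, that is, the event has small probability.

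\subsection{Sampling using Standard Connectivities}

We use the following lemma, and recall its short proof.

\begin{lemma}[Hariharan--Panigrahi~\cite{HP10}]
\label{lma:size}
In any graph, $\sum_e w_e/k_e\le n-1$.
\end{lemma}
\begin{proof}
The edges in a minimum cut of a nontrivial component contribute exactly $1$ to the sum. Deleting
them increases the number of components and does not decrease any other term. After at most $n-1$
such deletions, no edge is left.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:standard}]
If $p_e=1$, then $X_e=w_e$. Otherwise $X_e\in\{0,k_e/\rho\}$. The $X_e$ are independent and
unbiased, so $G'$ is a $\rho$-sample and Theorem~\ref{thm:main} applies. By Lemma~\ref{lma:size},
$\sum_ep_e\le\rho(n-1)$. The last claim follows from $I(\epsilon)\ge\epsilon^2/3$
(Lemma~\ref{lma:elementary}).
\end{proof}

\section{Proofs of Main Theorems}
\label{sec:proofs}

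\subsection{A Submodular Inequality for Connectivities}

Theorem~\ref{thm:entropy} depends on only a few properties of entropy, which we now isolate.

\begin{definition}
A real function $f$ on sets of unordered pairs of distinct vertices is a {\em transitive
polymatroid} if $f(\emptyset)=0$, $f$ is nondecreasing and submodular, and
$f(P\cup\{uv\})=f(P)$ whenever $u$ and $v$ are joined by a path of pairs in $P$. We write $f(uv)$ for
$f(\{uv\})$, and we put $f(uu)=0$.
\end{definition}

\noindent
For $k>0$, let $P_k$ be the set of all pairs $uv$, adjacent or not, with $\kappa(u,v)\ge k$.

\begin{theorem}
\label{thm:polymatroid}
For every graph $G$ and every transitive polymatroid $f$ on its vertex set,
\[
\int_0^\infty f(P_k)\,dk\;\le\;2\sum_{e\in E}w_e\,f(e).
\]
\end{theorem}

\noindent
When $f$ is the rank function of the graphic matroid, this is the familiar fact that a Gomory--Hu
tree~\cite{GH61} weighs at most twice as much as the graph. A long cycle shows that the constant
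$2$ is best possible.

We prove the theorem by eliminating one vertex at a time. To {\em split off} edges $av$ and $vb$
in an unweighted multigraph is to replace them by an edge $ab$, which is discarded if $a=b$. We use
the following classical result.

\begin{theorem}[Lov\'asz~\cite{Lovasz76}, Mader~\cite{Mader78}]
\label{thm:split}
Let $v$ be a vertex of an unweighted multigraph in which all degrees are even. The edges at $v$ can
be partitioned into pairs so that splitting off all the pairs leaves $\kappa(a,b)$ unchanged for all
distinct $a,b\ne v$.
\end{theorem}

\noindent
The choice of the vertex matters. We need a vertex that, at every scale $k$, sends few edges to
vertices that are not $k$-connected to it.

\begin{lemma}
\label{lma:vertex}
Every graph with at least one edge has a non-isolated vertex $v$ with the following property. For
every $k\in(0,d(v)]$, the edges that join $v$ to vertices $u$ with $\kappa(u,v)<k$ have total weight
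less than $k/2$.
\end{lemma}
\begin{proof}
Let $U_0$ be the vertex set of a component that has an edge. As long as $|U_i|\ge2$, let $U_{i+1}$
minimize $d(\cdot)$ over the nonempty proper subsets of $U_i$. All cut weights here are measured in
the whole graph. The sequence ends with a singleton $U_t=\{v\}$. Put $c_i=d(U_i)$, so that $c_0=0$
and $c_t=d(v)>0$. We make two claims for $0\le i<t$.

{\em Claim 1: the edges between $U_{i+1}$ and $V\setminus U_i$ have total weight at most $c_i/2$.}
The cut $\delta(U_i)$ consists of these edges, of weight $a$ say, and the edges between
$U_i\setminus U_{i+1}$ and $V\setminus U_i$, of weight $b$. By the choice of $U_{i+1}$,
\[
a-b=d(U_{i+1})-d(U_i\setminus U_{i+1})\le0.
\]
Since $a+b=c_i$, the claim follows.

{\em Claim 2: if $X\subseteq V$ separates two vertices of $U_i$, then $d(X)\ge c_{i+1}$.}
We use induction on $i$. For $i=0$, we have $d(X)\ge d(X\cap U_0)\ge c_1$. For $i\ge1$, pick
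$z\in U_{i-1}\setminus U_i$. Replacing $X$ by its complement if necessary, we may assume that
$z\in X$. Then $X\setminus U_i$ separates two vertices of $U_{i-1}$, so
$d(X\setminus U_i)\ge c_i=d(U_i)$ by induction. The posimodular inequality for cuts states that
\[
d(X)+d(U_i)\ge d(X\setminus U_i)+d(U_i\setminus X).
\]
Hence $d(X)\ge d(U_i\setminus X)$. This is at least $c_{i+1}$, because $U_i\setminus X$ is a nonempty
proper subset of $U_i$.

Now let $k\in(0,d(v)]$, and let $i$ be the largest index with $c_i<k$. Then $i<t$ and
$c_{i+1}\ge k$. By Claim~2, every vertex $u$ with $\kappa(u,v)<k$ lies outside $U_i$. By Claim~1, the
edges from $v$ to such vertices weigh at most $c_i/2<k/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polymatroid}]
Increasing the weights slightly does not decrease the left side, and changes the right side by an
arbitrarily small amount. So we may assume that the weights are rational. Both sides scale linearly
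with the weights, so we may assume that the weights are even integers. It therefore suffices to
prove the inequality for unweighted multigraphs with even degrees. We do so by induction on the
number of non-isolated vertices. If there is no edge, both sides are $0$.

Let $v$ be given by Lemma~\ref{lma:vertex}, and let $D=d(v)$. Split off the edges at $v$ as in
Theorem~\ref{thm:split}, in pairs $(a_jv,vb_j)$ for $j=1,\ldots,D/2$. The resulting multigraph
$G^-$ has even degrees, and $v$ is isolated in it. Its set $P^-_k$ of $k$-connected pairs is obtained
from $P_k$ by deleting the pairs that contain $v$. Put
\[
g_j=f(a_jv)+f(vb_j)-f(a_jb_j),\qquad \Delta_k=f(P_k)-f(P_k^-),
\]
and number the pairs so that $g_1\le g_2\le\cdots\le g_{D/2}$. In passing from $G$ to $G^-$, the
sum $\sum_ef(e)$ decreases by exactly $\sum_jg_j$. Also, $\Delta_k=0$ for $k>D$. By the inductive
hypothesis for $G^-$, it remains to show that
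\begin{equation}
\label{eq:step}
\int_0^D\Delta_k\,dk\le2\sum_{j=1}^{D/2}g_j.
\end{equation}

Fix $k\in(0,D]$. By Lemma~\ref{lma:vertex}, fewer than $k/2$ edges join $v$ to vertices that are not
$k$-connected to it. So there is an index $j\le\lceil k/2\rceil$ such that both $a=a_j$ and $b=b_j$
are $k$-connected to $v$. Recall that $k$-connectivity is transitive. Hence, for any pair
$uv\in P_k$, either $u=a$ or $ua\in P_k^-$. Since $f$ is transitive, it follows that
\[
f(P_k)=f(P_k^-\cup\{av,vb\}).
\]
Let $Q=\{ab\}$ if $a\ne b$, and $Q=\emptyset$ otherwise. Then $Q\subseteq P_k^-$. Using
submodularity, then transitivity, and then subadditivity, we get
\[
\Delta_k\le f(Q\cup\{av,vb\})-f(Q)=f(\{av,vb\})-f(ab)\le g_j\le g_{\lceil k/2\rceil}.
\]
Integrating over $k\in(0,D]$ gives~\eqref{eq:step}.
\end{proof}

\subsection{The Entropy of a Random Cut}
\label{sec:entropy}

We first record a bound on the sum in Theorem~\ref{thm:entropy}.

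\begin{lemma}
\label{lma:logsum}
Let $q_e\in[0,1]$ for $e\in E$, and suppose that $\bar c=\sum_ew_eq_e>0$. If the edges with $q_e>0$
have total weight at most $W$, then $\sum_ew_eh(q_e)\le\bar c\ln(\eul W/\bar c)$.
\end{lemma}
\begin{proof}
Since $-(1-q)\ln(1-q)\le q$, we have $h(q)\le q\ln(\eul/q)$. By concavity of the logarithm, with
sums taken over the edges with $q_e>0$,
\[
\sum_e\frac{w_eq_e}{\bar c}\ln\frac{\eul}{q_e}\le\ln\Big(\sum_e\frac{\eul w_e}{\bar c}\Big)
\le\ln\frac{\eul W}{\bar c}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Let $Z_{uv}$ be the indicator that $S$ separates $u$ and $v$. Let $f(P)$ be the joint entropy of the
variables $Z_{uv}$, $uv\in P$. Joint entropy is nondecreasing and submodular. Moreover, $Z_{uv}$ is
the sum modulo $2$ of these indicators along any path from $u$ to $v$. So $f$ is a transitive
polymatroid. We have $f(e)=h(q_e)$. Also $H(C_k)\le f(P_k)$, because $C_k$ is determined by the
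indicators of the pairs in $P_k$. The first claim now follows from Theorem~\ref{thm:polymatroid}.

Suppose that $d(S)\le c$ always, and let $\bar c=\ex[d(S)]$. If $\bar c=0$, there is nothing to prove.
Every edge with $q_e>0$ has $k_e\le c$, so these edges weigh at most $cn$ by Lemma~\ref{lma:size}.
Lemma~\ref{lma:logsum} bounds $\sum_ew_eh(q_e)$ by $\bar c\ln(\eul cn/\bar c)$. This expression is
increasing in $\bar c$ on $(0,c]$, so it is at most $c\ln(\eul n)$.
\end{proof}

\noindent
The theorem becomes false if $H(C_k)$ is replaced by the logarithm of the number of
$k$-projections. To see this, let $t=\lfloor\frac12\lg n\rfloor$ and $c=2^t$. Join $t$ cycles of
length about $n/t$ at a common vertex, and give the edges of the $i$th cycle weight $2^{i-1}$. Any
$2c/2^i$ edges of the $i$th cycle form a cut of weight $c$. For $k\in(2^{i-1},2^i]$, these cuts give
$n^{\Omega(c/k)}$ distinct $k$-projections. So the integral of the logarithm of the count is
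$\Omega(c\log^2n)$.

\subsection{A Union Bound over All Cuts}

The next lemma converts the entropy bound into a tail bound. Bounding the bias of an adaptively
selected statistic by the entropy of the selection is a standard information-theoretic argument;
see Russo and Zou~\cite{RZ16}, and~\cite{AAV18} for a multi-scale form.

\begin{lemma}
\label{lma:union}
Let $Y_e$, $e\in E$, be bounded random variables, and write $Y(A)=\sum_{e\in A}Y_e$. Suppose that
$\ex[\exp(Y(A))]\le1$ for every $A\subseteq E$. Let $\tau$ be a real number, and call a nonempty cut
$\delta(S)$ {\em bad} if
\[
\sum_{e\in\delta(S)}k_eY_e\ge\tau\,d(S).
\]
Then the probability that there is a bad cut is at most $60n^2\eul^{-\tau}$.
\end{lemma}
\begin{proof}
For a nonempty cut $\delta(S)$, let $k(S)=\max_{e\in\delta(S)}k_e$. Note that $k(S)\le d(S)$. For
each integer $j$, let $B_j$ be the event that some bad cut has $2^j\le k(S)<2^{j+1}$, and put
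\[
N_j=2^{-j}\sum_{e:\,k_e<2^{j+1}}w_e .
\]
We will show that
\begin{equation}
\label{eq:class}
\pr[B_j]\le\eul^2N_j^2\,\eul^{-\tau}.
\end{equation}

Assume that $\beta=\pr[B_j]>0$. On the event $B_j$, let $S$ be the first set, in some fixed order,
that witnesses $B_j$. Write $\pr_j$ and $\ex_j$ for probability and expectation conditioned on
$B_j$. Let $C_k$ be the $k$-projection of $\delta(S)$; its entropy is taken under $\pr_j$.

Fix $k>0$ and a nonempty set $A\subseteq E$ with $\pi(A)=\pr_j[C_k=A]>0$. The event
${\cal E}=B_j\cap\{C_k=A\}$ has probability $\beta\pi(A)$. By Jensen's inequality and the hypothesis,
\[
\ex[Y(A)\mid{\cal E}]\le\ln\ex[\exp(Y(A))\mid{\cal E}]\le\ln\frac1{\beta\pi(A)}.
\]
Multiply by $\pi(A)$ and sum over all such $A$. Since $Y(\emptyset)=0$, we obtain
\begin{equation}
\label{eq:scale}
\ex_j[Y(C_k)]\le H(C_k)+\pr_j[C_k\ne\emptyset]\ln\frac1\beta.
\end{equation}

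We now integrate~\eqref{eq:scale} over $k>0$. An edge $e\in\delta(S)$ lies in $C_k$ exactly when
$k\le k_e$. Hence, on $B_j$,
\[
\int_0^\infty Y(C_k)\,dk=\sum_{e\in\delta(S)}k_eY_e\ge\tau\,d(S),
\qquad
\int_0^\infty\mathbf 1[C_k\ne\emptyset]\,dk=k(S)\le d(S).
\]
Let $\bar c=\ex_j[d(S)]$, so that $\bar c\ge2^j$. Only edges with $k_e<2^{j+1}$ can lie in
$\delta(S)$, and these have total weight $2^jN_j$. So Theorem~\ref{thm:entropy} and
Lemma~\ref{lma:logsum} give
\[
\int_0^\infty H(C_k)\,dk\le2\bar c\ln\frac{\eul\,2^jN_j}{\bar c}\le2\bar c\ln(\eul N_j).
\]
Altogether, $\tau\bar c\le2\bar c\ln(\eul N_j)+\bar c\ln(1/\beta)$, which is~\eqref{eq:class}.

It remains to sum over $j$. If $k_e<2^{j+1}$, then $2^{-j}<2/k_e$. So an edge $e$ contributes at most
$2w_e/k_e$ to each $N_j$ and, by a geometric series, at most $4w_e/k_e$ to $\sum_jN_j$. By
Lemma~\ref{lma:size}, $\max_jN_j\le2n$ and $\sum_jN_j\le4n$. Therefore
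$\sum_j\pr[B_j]\le8\eul^2n^2\eul^{-\tau}\le60n^2\eul^{-\tau}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $x>-1$ with $x\ne0$. Let $\theta=\ln(1+x)$, and define
\[
Y_e=\frac{\rho}{k_e}\,(\theta X_e-xw_e).
\]
These variables are bounded. By unbiasedness, $\rho$-smallness and Lemma~\ref{lma:elementary}(a)
with $M=k_e/\rho$, we have $\ex[\exp(Y_e)]\le1$ for each $e$. Given $A\subseteq E$, apply negative
dependence with $s_e=\theta\rho/k_e$ for $e\in A$ and $s_e=0$ otherwise. This gives
$\ex[\exp(Y(A))]\le1$.

Suppose that $x>0$ and $d'(S)\ge(1+x)d(S)$, or that $x<0$ and $d'(S)\le(1+x)d(S)$. Since $\theta$ has
the same sign as $x$, in both cases
\[
\sum_{e\in\delta(S)}k_eY_e=\rho\,\big(\theta d'(S)-xd(S)\big)\ge\rho\,I(x)\,d(S).
\]
Both tail bounds now follow from Lemma~\ref{lma:union} with $\tau=\rho I(x)$. For the last claim,
take $x=\pm\epsilon$ and use $I(-\epsilon)\ge I(\epsilon)$ from Lemma~\ref{lma:elementary}(b). When
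$\epsilon=1$, only the upper tail is needed.
\end{proof}

\section{Linear-Time Sampling in Graphs with Arbitrary Edge Weights}
\label{sec:weighted}

In this section we prove Theorem~\ref{thm:algo}. The algorithm repeatedly sets aside the edges that
may have low connectivity relative to their weight, and discards half of the rest. Repeated halving
is also used in~\cite{FHHP19,KX16,FdV23}. The new part is a linear-time procedure that finds the
edges to set aside. It takes the place of the packing of maximum spanning forests, which is the
bottleneck in~\cite{FdV23}.

\begin{lemma}
\label{lma:filter}
Given a weighted graph and an integer $r\ge1$, one can deterministically find, in
$O(m+rn+n\log n)$ time, a set $L$ of at most $8r(n-1)$ edges such that $k_e>rw_e/2$ for every
$e\notin L$.
\end{lemma}

\noindent
We use the forests of Nagamochi and Ibaraki, or {\em NI forests}.

\begin{lemma}[Nagamochi--Ibaraki~\cite{NI92}]
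\label{lma:ni}
The edges of an unweighted multigraph without isolated vertices can be partitioned, in time linear
in their number, into forests $T_1,T_2,\ldots$ such that the endpoints of each edge of $T_i$ are
connected in each of $T_1,\ldots,T_{i-1}$.
\end{lemma}

\noindent
In particular, every cut that contains an edge outside the first $r$ forests has more than $r$
edges. Contracting such edges is an idea used by Matula~\cite{Matula93} and by Bencz\'ur and
Karger~\cite{BK}. We apply it to all weight scales in one pass, from heavy to light.

\paragraph{The Procedure.}
Define the {\em level} of an edge to be $\ell(e)=\lfloor\lg w_e\rfloor$. We maintain a partition of
$V$ into {\em supernodes}, and an unweighted loopless multigraph $\Gamma$ on the supernodes. At the
start, the supernodes are singletons, $\Gamma$ has no edges, and $L=\emptyset$. We run one phase for
each integer $j$, in decreasing order. Phase $j$ is as follows.
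\begin{enumerate}
\item Replace every edge of $\Gamma$ by two parallel copies. Add to $\Gamma$ one copy of each edge of
level $j$ whose endpoints lie in different supernodes.
\item\label{st:contract} Compute NI forests of $\Gamma$. If the first $r$ forests contain fewer than
half of the edges of $\Gamma$, then contract all edges outside these forests, discard loops, and
repeat this step.
\item Add to $L$ each edge of level $j$ whose endpoints still lie in different supernodes.
\end{enumerate}
A phase does nothing if $\Gamma$ has no edges and there is no edge of level $j$. Such phases are
skipped. After step~1 of phase $j$ and throughout the rest of that phase, $\Gamma$ consists of exactly
$2^{\ell(e)-j}$ copies of each edge $e$ that has $\ell(e)\ge j$ and joins different supernodes.

\begin{lemma}
\label{lma:filter-con}
During phase $j$, any two vertices $u,v$ in the same supernode have $\kappa(u,v)\ge r2^j$.
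Consequently, $k_e>rw_e/2$ for every $e\notin L$.
\end{lemma}
\begin{proof}
The first claim is preserved when $j$ decreases, so consider a contraction in phase $j$. Let
$d(S)<r2^j$. By induction, $S$ splits no supernode, so it defines a cut in $\Gamma$. This cut has at
most $d(S)/2^j<r$ edges, and hence contains none of the contracted edges. So $S$ splits no supernode
after the contraction either.

If $e\notin L$, then its endpoints lie in one supernode at the end of phase $\ell(e)$. Thus
$k_e\ge r2^{\ell(e)}>rw_e/2$.
\end{proof}

\noindent
Let $a_j$ be the number of edges in $\Gamma$ at the end of phase $j$, and let $n_j$ be the number of
supernodes at that time. Each edge added to $L$ in phase $j$ is counted in $a_j$. So the next lemma
bounds $|L|$. It will also bound the running time.

\begin{lemma}
\label{lma:filter-size}
$\sum_ja_j\le8r(n-1)$.
\end{lemma}
\begin{proof}
At the end of phase $j$, at least $a_j/2$ edges of $\Gamma$ lie in $r$ forests. In particular,
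$a_j\le2r(n-1)$. The number of copies of an edge doubles in each phase until the edge disappears, so
only finitely many $a_j$ are nonzero.

We divide the edges of these $r$ forests according to their status at the end of phase $j-2$. An edge
that still joins different supernodes has turned into four edges of $\Gamma$, so there are at most
$a_{j-2}/4$ such edges. Every other edge lies inside one of the $n_{j-2}$ supernodes. A forest on the
$n_j$ earlier supernodes contains at most $n_j-n_{j-2}$ edges of this kind. Hence
\[
\frac{a_j}2\le\frac{a_{j-2}}4+r\,(n_j-n_{j-2}).
\]
Summing over all integers $j$ gives $\frac14\sum_ja_j\le2r(n-1)$.
\end{proof}

\paragraph{Time Complexity.}
Suppose first that the edges are already grouped by level, in decreasing order. Let $b_j$ be the
number of edges of level $j$. In phase $j$, step~\ref{st:contract} starts with at most $2a_{j+1}+b_j$
edges, and each repetition at least halves this number. We ignore isolated supernodes, so by
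Lemma~\ref{lma:ni} the phase takes $O(a_{j+1}+b_j)$ time, apart from updating the partition. By
Lemma~\ref{lma:filter-size}, these costs add up to $O(m+rn)$. To maintain the partition, we store with
each vertex the name of its supernode, and rename the smaller side in each merge. Each lookup then
takes constant time, and all merges together take $O(n\log n)$ time.

It remains to group the edges by level without sorting all $m$ weights. We use a maximum spanning
forest, as in the windowing technique of~\cite{BK}. Find such a forest $T$ in $O(m+n\log n)$
time~\cite{FT87}, and sort its edges. For each edge $e$, find a lightest edge on the path in $T$
between the endpoints of $e$, and let $u_e$ be its weight. This is a least common ancestor query in
the tree that records the merges made by Kruskal's algorithm on $T$. So it takes constant time per
edge, after $O(n\log n)$ preprocessing~\cite{HT84}. We have $w_e\le u_e\le k_e$.

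An edge with $u_e\ge rw_e$ already satisfies $k_e>rw_e/2$. We leave all such edges out of $L$, and run
the procedure on the remaining graph. This is valid because connectivities in a subgraph are lower
bounds on those in $G$. Each remaining edge satisfies
\[
\lfloor\lg u_e\rfloor-\lceil\lg r\rceil\le\ell(e)\le\lfloor\lg u_e\rfloor.
\]
So all levels lie in a union of at most $n-1$ intervals of $\lceil\lg r\rceil+1$ consecutive integers,
one for each edge of $T$. Since the edges of $T$ are sorted, we can list this union in order, in an
array of buckets, in $O(rn)$ time. Each edge of $T$ stores the position of its interval. An edge $e$
then finds its bucket in constant time from the offset $\lfloor\lg u_e\rfloor-\ell(e)$. This completes
the proof of Lemma~\ref{lma:filter}.

\begin{proof}[Proof of Theorem~\ref{thm:algo}]
Let $m^*=Cn\ln n/\epsilon^2$, where $C$ is a sufficiently large constant depending on $\gamma$. If
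$m\le m^*$, we output $G$. Otherwise, we first move the total weight of each class of parallel edges
onto one of its members, using radix sort in $O(m)$ time. The resulting graph $G_0$ has the same cut
weights as $G$, and fewer than $n^2$ edges.

While the current graph $G_i$ has $m_i>m^*$ edges, we form $G_{i+1}$ as follows.
\begin{enumerate}
\item Apply Lemma~\ref{lma:filter} to $G_i$ with $r=\lfloor m_i/(32n)\rfloor$ to get $L$. If the number
of edges outside $L$ is odd, move one of them into $L$.
\item Keep the edges of $L$ with their current weights.
\item Pair up the other edges arbitrarily. Independently for each pair, keep one of the two edges
uniformly at random, and double its weight.
\end{enumerate}
The output is the first graph with at most $m^*$ edges.

Since $m_i>m^*\ge32n$, we have $r\ge m_i/(64n)$. Also $|L|\le8rn\le m_i/4$, so
$m_{i+1}=(m_i+|L|)/2\le5m_i/8$. Round $i$ takes $O(m_i+rn+n\log n)=O(m_i)$ time. Hence there are
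$O(\log n)$ rounds, and the total time is $O(m)$ on every run.

We claim that, conditioned on $G_i$, the graph $G_{i+1}$ is an $(r/4)$-sample of $G_i$. It is clearly
unbiased. An edge $e\notin L$ has $X_e\le2w_e<4k_e/r$, where weights and connectivities refer to
$G_i$. For negative dependence, it suffices to consider one pair $e,e'$. Put $y=\exp(2s_ew_e)$ and
$z=\exp(2s_{e'}w_{e'})$. The required inequality is $(y+z)/2\le(1+y)(1+z)/4$. This is equivalent to
$(1-y)(1-z)\ge0$, which holds because $s_e$ and $s_{e'}$ do not have opposite signs.

Let $\epsilon_i=\frac{\epsilon}{10}\sqrt{m^*/m_i}$. Then
\[
\frac r4\,I(\epsilon_i)\ge\frac{m_i}{256n}\cdot\frac{\epsilon_i^2}3=\frac{C\ln n}{76800}.
\]
Apply Theorem~\ref{thm:main} in each round and take a union bound. If $C$ is large enough, then with
probability at least $1-n^{-\gamma}$ we have $G_{i+1}\in(1\pm\epsilon_i)G_i$ in all rounds. Since
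$m_i>m^*$ in the last round,
\[
\sum_i\epsilon_i\le\frac\epsilon{10}\sum_{t\ge0}(5/8)^{t/2}<\frac\epsilon2.
\]
So $\prod_i(1+\epsilon_i)\le\eul^{\epsilon/2}\le1+\epsilon$ and $\prod_i(1-\epsilon_i)\ge1-\epsilon$.
The output is therefore in $(1\pm\epsilon)G$.
\end{proof}

\section{The Sampling Threshold and Other Sampling Schemes}
\label{sec:schemes}

\subsection{Optimality of the Rate}

The lower bound comes from the cycle, the usual extremal example for cut counting.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Replace each edge of an $n$-cycle by a {\em bundle} of $K$ parallel unit edges, where $K$ is large.
Every edge has connectivity $2K$. So it is kept with probability $\rho/(2K)$, and then has weight
$2K/\rho$. Let $\mu=\rho/2$, and call a bundle {\em overweight} if more than $(1+\epsilon)\mu$ of its
edges are kept. Such a bundle has weight more than $(1+\epsilon)K$ in the skeleton. Any two bundles
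form a cut, so sampling fails whenever two bundles are overweight.

As $K\to\infty$, the number of edges kept from a bundle converges in distribution to a Poisson
variable with mean $\mu$. By Lemma~\ref{lma:poisson}, for large enough $K$ each bundle is overweight,
independently, with some probability
\[
q\ge\frac{\eul^{-\rho I(\epsilon)/2}}{11\sqrt\rho}.
\]
At least two of the $n$ bundles are overweight with probability $\Omega(\min(1,(nq)^2))$, and this
probability tends to $1$ if $nq\to\infty$. For $\rho=(2-\eta)\ln n/I(\epsilon)$, we have
$nq\ge n^{\eta/2}/(11\sqrt\rho)\to\infty$.
\end{proof}

\subsection{Sampling using Other Connectivity Parameters}

Suppose that $0<\lambda_e\le k_e$ for every edge. Keep each edge independently with probability
$p_e=\min(1,\rho w_e/\lambda_e)$, and give it weight $w_e/p_e$. The result is a $\rho$-sample, so the
failure bound of Theorem~\ref{thm:standard} holds unchanged.

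Strong connectivities and effective conductances both satisfy $\lambda_e\le k_e$ and
$\sum_ew_e/\lambda_e\le n-1$ (see~\cite{HP10}). We thus recover the size bound
$O(n\log n/\epsilon^2)$ of~\cite{BK} and, for cuts, that of~\cite{SS11}. In the proof of
Theorem~\ref{thm:lower}, every edge has strong connectivity $2K$. So $2\ln n/I(\epsilon)$ is the
asymptotic threshold for sampling by strong connectivity as well.

\subsection{Sampling using Certificates}

The framework of~\cite{HP10} samples each unit edge $e$ with probability
$\min(1,96\alpha\ln n/(0.38\lambda_e\epsilon^2))$, for parameters $\alpha$ and $\lambda_e$. It requires
a certificate, which consists of graphs $G_i$ and numbers $\pi_i$ with two properties. First, each
edge with $2^i\le\lambda_e<2^{i+1}$ is $\pi_i$-heavy in $G_i$. Second,
$\sum_i2^{i-1}d_{G_i}(S)/\pi_i\le\alpha\,d(S)$ for every $S$.

Consider an edge $e$ with $2^i\le\lambda_e<2^{i+1}$, and let $\delta(S)$ be a minimum cut between its
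endpoints. Then $d_{G_i}(S)\ge\pi_i$, so $2^{i-1}\le\alpha k_e$ and $\lambda_e<4\alpha k_e$. Every
certified scheme therefore produces a $\rho$-sample with $\rho=63\ln n/\epsilon^2$, and is covered by
Theorem~\ref{thm:main}. The inequality $\lambda_e<4\alpha k_e$ is the only consequence of the
certificate that we need.

\appendix

\section{Elementary Estimates}

\begin{lemma}
\label{lma:elementary}
\begin{enumerate}
\item[(a)] Let $M>0$, and let $X$ be a random variable with mean $w\ge0$ that either is constant or
takes values in $[0,M]$. Then $\ex[\exp(\theta X/M)]\le\exp((\eul^\theta-1)w/M)$ for every real
$\theta$.
\item[(b)] We have $I(\epsilon)\ge\epsilon^2/3$ for $\epsilon\in(0,1]$, and
$I(-\epsilon)\ge I(\epsilon)$ for $\epsilon\in(0,1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $X$ is constant, use $\theta\le\eul^\theta-1$. Otherwise, convexity gives
$\exp(\theta X/M)\le1+(\eul^\theta-1)X/M$. Take expectations and use $1+y\le\eul^y$.

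(b) Since $I(0)=I'(0)=0$ and $I''(x)=1/(1+x)$, for $x\ne0$ we have
\[
\frac{I(x)}{x^2}=\int_0^1\frac{1-u}{1+xu}\,du.
\]
The right side is decreasing in $x$, and its value at $x=1$ is $2\ln2-1>1/3$.
\end{proof}

\begin{lemma}
\label{lma:poisson}
Let $N$ be a Poisson variable with mean $\mu=\rho/2\ge1$, and let $\epsilon\in(0,1]$. Then
\[
\pr[N>(1+\epsilon)\mu]\ge\frac{\eul^{-\rho I(\epsilon)/2}}{10\sqrt\rho}.
\]
\end{lemma}
\begin{proof}
Let $s=\lfloor(1+\epsilon)\mu\rfloor+1$, so that $s\le3\mu$. Since $s!\le\eul\sqrt s\,(s/\eul)^s$,
\[
\pr[N=s]=\frac{\eul^{-\mu}\mu^s}{s!}\ge\frac{\exp(-\mu I(s/\mu-1))}{\eul\sqrt s}.
\]
We have $\epsilon<s/\mu-1\le\epsilon+1/\mu\le2$, and $I'(x)=\ln(1+x)\le\ln3$ on $[0,2]$. Hence
$\mu I(s/\mu-1)\le\mu I(\epsilon)+\ln3$. It follows that
$\pr[N=s]\ge\eul^{-\mu I(\epsilon)}/(3\eul\sqrt{3\mu})$. Finally,
$3\eul\sqrt{3\mu}=3\eul\sqrt{3/2}\,\sqrt\rho<10\sqrt\rho$.
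\end{proof}

\end{document}
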